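\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pk}{{\mathfrak a}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cF}{{\mathcal F}}
\let\phi=\varphi
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\title{Rate of escape through two-dimensional\\ random interlacements: a sharp phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two-dimensional Brownian random interlacement is a Poisson soup, of intensity $\alpha$, of Brownian paths conditioned to avoid the unit disk. The complement of its unit sausage has zero density and never percolates. We study the least length that a path must spend in the sausage in order to reach distance $r$:\\
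\phantom{}\qquad (i) we find a critical intensity $\alpha_c\in[1/24,1/2)$ such that this length is $o(r)$ for $\alpha<\alpha_c$ and $(1-o(1))r$ for $\alpha>\alpha_c$;\\
\phantom{}\qquad (ii) we show that its growth exponent is $\inf_{\xi>0}\xi(Q(\xi)+2\sqrt\alpha)$, where $Q$ is the distance exponent of Liouville quantum gravity. This identifies $\alpha_c$.\\
The same transition occurs for the lattice interlacement, and for simple random walk on the torus at $\alpha$ times the cover time.
\\[.3cm]\textbf{Keywords:} random interlacements, conditioned Brownian motion, vacant set, first passage percolation, sharpness, Liouville quantum gravity, isomorphism theorem
\\[.3cm]\textbf{AMS 2020 subject classifications:} 60K35, 60J65, 60G50, 60G60
\end{abstract}

\tableofcontents

\section{Introduction}

The two-dimensional Brownian random interlacement ${\rm BRI}(\alpha)$ of Comets and Popov \cite{CP20} is a Poisson soup of planar Brownian paths conditioned never to enter the unit disk. Like its lattice version ${\rm RI}(\alpha)$ \cite{CPV}, it describes the surroundings of an unvisited point of the torus at $\alpha$ times the cover time. Collin and Comets \cite{CC} determined how fast one conditioned path escapes to infinity; see \cite{CoP} for the walk. Here we ask how costly it is to escape through the whole soup. Let $S^\alpha$ be the set of points within distance $1$ of ${\rm BRI}(\alpha)$, and put
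\begin{equation}\label{def:T}
T(x)=\inf_{\gamma:\,0\to x}\int_\gamma {\mathbf 1}_{S^\alpha}(z)\,|dz|\;,\qquad T_r=\inf_{|x|\geq r}T(x)\;,
\end{equation}
where $\gamma$ ranges over rectifiable paths. Thus travel is free in the \emph{vacant set} $\R^2\setminus S^\alpha$.

In dimensions $d\geq3$, interlacements were introduced to understand when a random walk fragments the torus \cite{BS,Sz10}. The central fact there is that the vacant set has a percolation transition \cite{Sz10,SS}, now known to be sharp \cite{DGRST}; passage times like \eqref{def:T} are studied in \cite{AP}. In the plane this transition is absent, because the trajectories make circuits around every point (see \cite{FK} for the torus). The transition known so far takes place at $\alpha=1$, beyond which the vacant set is bounded \cite{CPV,CP17,CP20}. It concerns the existence of distant vacant points, and does not say whether they can be used to travel.

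A point at distance $r$ is vacant with probability $r^{-\alpha+o(1)}$. One might therefore expect $T(x)\sim|x|$ for every $\alpha>0$. In fact the planar model has a sharp connectivity transition of its own, at which the time constant jumps from $0$ to its largest possible value.

\begin{theo}\label{th:A}
There is $\alpha_c\in[\frac1{24},\frac12)$ such that, almost surely,
\[
\lim_{|x|\to\infty}\frac{T(x)}{|x|}=
\begin{cases}0&\text{if }\alpha<\alpha_c,\\ 1&\text{if }\alpha>\alpha_c.\end{cases}
\]
\end{theo}

The critical point, and the rate of escape below it, are given by Liouville quantum gravity. Let $Q(\xi)$ be the exponent of Liouville first passage percolation (LFPP): when lengths are weighted by $e^{\xi\phi}$, with $\phi$ a free field, a square of side $N$ is crossed at cost $N^{\xi Q(\xi)+o(1)}$.

\begin{theo}\label{th:B}
For every $\alpha>0$, almost surely,
\[
\lim_{r\to\infty}\frac{\ln T_r}{\ln r}=\inf_{\xi>0}\ \xi\big(Q(\xi)+2\sqrt\alpha\big)\;.
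\]
Moreover $2\sqrt{\alpha_c}=\sup_{\xi>0}\big(\xi^{-1}-Q(\xi)\big)$.
\end{theo}

Both theorems also hold for ${\rm RI}(\alpha)$ and, in probability, for simple random walk on the torus. We do not decide the time constant at $\alpha=\alpha_c$. The numerical value of $\alpha_c$ depends on the function $Q$, which is not known explicitly.

The upper bound in Theorem \ref{th:B} is the easy half. By an argument of Lupu \cite{Lu}, the vacant set contains a level set of the free field, and LFPP geodesics find shortcuts through it. That such shortcuts exist at arbitrarily small $\xi$ is due to Ding and Goswami \cite{DGo}. Our task is to show that there are no better ones, and above $\alpha_c$ that they cannot save even a small fraction of the length. We use three arguments.
\begin{itemize}
\item Isomorphism theorems add an independent field to the local times, and its extremes are as large as the quantities we need to control. We select a hypothetical bad box from the local times alone. The added field is then typical at that box.
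\item A weight with values $0$ and $1$ is not bounded below by an exponential. We compare it with LFPP whose parameter $\xi$ is chosen anew in each box. This imitates the proof of Hopf's formula for Hamilton--Jacobi equations by travelling waves, and needs no convexity of $\xi Q(\xi)$.
\item Exponents only give $r^{1-o(1)}$ above $\alpha_c$. To reach $(1-o(1))r$ we build a second renormalization, on a family of strictly convex norms, which loses no constant factor from one scale to the next.
\end{itemize}
The closest earlier work is on the free field. Ding, Gwynne and Sep\'ulveda \cite{DGS} proved $Q>0$ by a multiscale use of level sets. Ding and Zhang \cite{DZ} bounded the length of LFPP geodesics by cutting paths into nearly straight and wiggly pieces, and our third argument borrows this dichotomy. Abe and Biskup \cite{AB} related the counting measure of unvisited sites to Liouville \emph{measure}; Theorem \ref{th:B} is a metric counterpart at the level of exponents.

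Section \ref{sec:main} states the results for the three models. Section \ref{sec:gauss} relates the models to one Gaussian field. The exponent is computed in Section \ref{sec:exp}, sharpness is proved in Section \ref{sec:sharp}, and Section \ref{sec:torus} treats the torus.

\section{Main results}\label{sec:main}

Write $D(r)$ for the closed disk of radius $r$ about $0$, and $\pk(x)=\frac2\pi\ln|x|+O(1)$ for the potential kernel of simple random walk. The set ${\rm RI}(\alpha)$ is the random interlacement at level $\pi\alpha$ on the transient graph $\Z^2\setminus\{0\}$ with conductances $\pk(x)\pk(y)/4$ \cite{CPV}. The set ${\rm BRI}(\alpha)\cap D(R)$, for $R>1$, is traced by a Poisson$(2\alpha\ln R)$ number of independent conditioned Brownian motions (Doob transforms by $\ln|x|$) started uniformly on $\partial D(R)$ \cite{CP20}.

For ${\rm RI}(\alpha)$, let $T(x)$ be the least number of occupied sites on a nearest-neighbour path from $0$ to $x$, and let $\|\cdot\|$ be the $\ell^1$ norm. For ${\rm BRI}(\alpha)$, let $\|\cdot\|=|\cdot|$. In both cases $|v|\leq\|v\|\leq\sqrt2|v|$.

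To define $Q$, let $\mathsf W$ be a space-time white noise, $p_u$ the planar heat kernel, and
\[
\psi_{s,t}(z)=\sqrt\pi\int_{s^2}^{t^2}\!\int_{\R^2}p_{u/2}(z-w)\,\mathsf W(dw,du)\;,\qquad 0<s\leq t.
\]
This smooth stationary field has covariance $\int_{s^2}^{t^2}e^{-|z-z'|^2/2u}\frac{du}{2u}$ and variance $\ln(t/s)$. Disjoint ranges of scales give independent fields, and $\psi_{cs,ct}(c\,\cdot)$ has the law of $\psi_{s,t}$.

We use the following result of Ding and Gwynne \cite[Sections 2 and 3]{DG23}, which incorporates tail bounds from \cite{DDDF}. For each $\xi>0$ there is $q(\xi)=\xi Q(\xi)>0$ with this property. Fix a rectangle $\mathcal R$ and two opposite sides. Let $d_\rho$ be the infimum of $\int_\gamma e^{\xi\psi_{1,\rho}}|dz|$ over paths in $\rho\mathcal R$ joining the corresponding sides. Then, for all $\eta,k>0$, as $\rho\to\infty$ through powers of $2$,
\begin{equation}\label{eq:DG}
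\IP\big(\rho^{q(\xi)-\eta}\leq d_\rho\leq\rho^{q(\xi)+\eta}\big)=1-O(\rho^{-k})\;.
\end{equation}
We also use that $q(1/\sqrt6)=5/6$ \cite{DG20}. Set $q(0)=1$. A bound on the maximum of the field (Lemma \ref{lem:reg}) gives $|q(\xi)-1|\leq3\xi$. Define
\[
\chi(a)=\inf_{\xi\geq0}\big(q(\xi)+a\xi\big)\;,\qquad a_c=\sup_{\xi>0}\frac{1-q(\xi)}{\xi}\;,\qquad \alpha_c=\frac{a_c^2}4\;.
\]
On $(0,\infty)$ the function $\chi$ is concave, hence continuous, and takes values in $(0,1]$. It equals $1$ exactly when $a\geq a_c$.

\subsection{Results for the interlacements}

The next two statements hold for both ${\rm BRI}(\alpha)$ and ${\rm RI}(\alpha)$. They contain Theorems \ref{th:A} and \ref{th:B}.

\begin{theo}\label{th:exp}
For every $\alpha>0$, almost surely, $\ln T_r/\ln r\to\chi(2\sqrt\alpha)$ as $r\to\infty$.
\end{theo}

\begin{theo}\label{th:sharp}
(i) If $\alpha<\alpha_c$, there is $\beta<1$ such that a.s. $T(x)\leq|x|^\beta$ for all large $|x|$.\\
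(ii) If $\alpha>\alpha_c$, then a.s. $T(x)/\|x\|\to1$ as $|x|\to\infty$.\\
(iii) We have $1/24\leq\alpha_c<1/2$.
\end{theo}

\subsection{Random walk on the torus}\label{sec:restorus}

Run simple random walk on $(\Z/n\Z)^2$ for $\lfloor\frac{4\alpha}\pi n^2\ln^2n\rfloor$ steps, which is asymptotically $\alpha$ times the cover time \cite{DPRZ04}. Let $T^{(n)}(x,y)$ be the least number of visited sites on a path from $x$ to $y$, and let $d$ be the graph distance.

\begin{theo}\label{th:torus}
The following limits hold in probability as $n\to\infty$.\\
(i) If $x_n,y_n$ are deterministic and $\liminf d(x_n,y_n)/n>0$, then
\[
\ln T^{(n)}(x_n,y_n)/\ln n\to\chi(2\sqrt\alpha)\;.
\]
(ii) If $\alpha<\alpha_c$, then $n^{-\beta}\max_{x,y}T^{(n)}(x,y)\to0$ for some $\beta<1$.\\
(iii) If $\alpha>\alpha_c$, then $n^{-1}\max_{x,y}|T^{(n)}(x,y)-d(x,y)|\to0$.
\end{theo}

For $\alpha<1$ there are $n^{2-2\alpha+o(1)}$ unvisited sites \cite{DPRZ06}. Since $\alpha_c<1/2$, they stop being useful while there are still far more than $n$ of them.

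\section{Gaussian structure}\label{sec:gauss}

Throughout, $N$ is a large power of $2$ and $K=\ln N$. An event holds \emph{with high probability} (w.h.p.) if its probability is $1-O(K^{-2})$. Such errors are summable over $N$. Terms $o(\cdot)$ stand for deterministic bounds, uniform over the points, squares and paths considered, all other parameters being fixed.

A \emph{cell} is a closed unit square centred at a site of $\Z^2$. For a square $B$, let $z_B$ be its centre and $kB$ its concentric dilate by $k$. Let $\Lambda$ be a square of $N\times N$ cells. \emph{Dyadic squares} are those of the grids of sides $1,2,4,\dots,N$ aligned with $\Lambda$. We write $[f]_B$ for the root mean square of $f$ over the sites of $B$, and we set $\Phi_s=\psi_{s,N}$ and $\Phi=\Phi_1$.

\subsection{Free fields}

\begin{lem}\label{lem:reg}
W.h.p., for all powers of two $1\leq s\leq t\leq N$ and all dyadic squares $B\subset9\Lambda$ of side $s$,
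\[
\sup_{9\Lambda}s|\nabla\psi_{s,t}|\leq K^{2/3},\qquad \sup_{9\Lambda}|\psi_{s,t}|\leq3\sqrt{K\ln(t/s)}+K^{2/3},\qquad[\psi_{1,s}]_B\leq K^{2/3}.
\]
\end{lem}

\begin{proof}
The first and second derivatives of $\psi_{s,t}$ have variances $O(s^{-2})$ and $O(s^{-4})$. The inequalities of Dudley and Borell give
\begin{equation}\label{eq:grad}
\IP\big(\sup_Bs|\nabla\psi_{s,t}|>u\big)\leq Ce^{-cu^2}.
\end{equation}
The first two claims follow by union bounds over squares and sites. For the third, $\E[\psi_{1,s}]_B\leq\sqrt K$, and the covariance of $\psi_{1,s}(x)$ and $\psi_{1,s}(y)$ has bounded average over $y\in B$. By Schur's test and Gaussian concentration, $\IP([\psi_{1,s}]_B>\sqrt K+u)\leq e^{-cu^2}$. A union bound concludes.
\end{proof}

In particular, w.h.p. $\Phi$ varies by $o(K)$ over distances up to $K^7$.

Lattice free fields are normalized to have covariance $\pi/2$ times the Green function of the killed walk. Call a field $\phi$ \emph{standard} if it can be coupled with $\mathsf W$ so that w.h.p. $\phi_x=\Phi(x)+o(K)$ at all sites of $9\Lambda$.

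\begin{lem}\label{lem:std}
The following fields are standard:\\
(i) the free field on $\Z^2$ pinned at a site within distance $O(N)$ of $\Lambda$;\\
(ii) a centred free field on a graph containing $20\Lambda$, with no pinned site in $20\Lambda$ and with variances $O(K)$ there.
\end{lem}

\begin{proof}
(i) Take the pinned site as origin. The increments of $\phi$ and $\Phi$ have spectral densities
\[
f(\theta)^2=\frac{{\mathbf 1}\{\theta\in[-\pi,\pi]^2\}}{4\pi(2-\cos\theta_1-\cos\theta_2)}\;,\qquad f_N(\theta)^2=\frac{e^{-|\theta|^2/2}-e^{-N^2|\theta|^2/2}}{2\pi|\theta|^2}\;.
\]
Drive both by the same spectral noise. Then $\phi_x-\Phi(x)+\Phi(0)$ has variance $\int|e^{i\theta\cdot x}-1|^2(f-f_N)^2d\theta$. For $|\theta|\leq1$ we have $|f-f_N|\leq C|\theta|^{-1}(|\theta|^2+e^{-N^2|\theta|^2/2})$, so this variance is $O(1)$ when $|x|=O(N)$. Since $\Phi(0)$ has variance $K$, a union bound proves (i).

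(ii) Write $\phi=\phi^0+H$, where $\phi^0$ is the zero-boundary field in $20\Lambda$ and $H$ is harmonic there. Then $\max_{9\Lambda}|H|\leq C[H]_{20\Lambda}$. The right side is a norm of a Gaussian vector and has second moment $O(K)$, so it is at most $K^{2/3}$ w.h.p. The same decomposition applies to the field of (i) pinned outside $20\Lambda$. Use the same $\phi^0$ for both.
\end{proof}

\subsection{Local times}

A nonnegative field $\ell$ is a \emph{Ray--Knight field of level $a>0$} on $\Lambda$ if, on some extension of the probability space,
\begin{equation}\label{eq:RK}
\ell_x^2+\phi_x'^{\,2}=(\phi_x+m_x)^2\qquad\text{at all sites of }9\Lambda.
\end{equation}
Here $\phi$ and $\phi'$ are standard, $\phi'$ is independent of $\ell$, and $m_x=aK+o(K)$ is deterministic. We attach white-noise fields $\Phi_s$ to $\phi$ and $\Phi'_s$ to $\phi'$, keeping all primed fields independent of $\ell$. Put $h_B=[\ell]_B$ and $g_B=[\phi']_B$. By Lemma \ref{lem:reg}, w.h.p., for all dyadic $B\subset9\Lambda$ of side $s$,
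\begin{equation}\label{eq:box}
\sqrt{h_B^2+g_B^2}=|\Phi_s(z_B)+aK|+o(K)\;,\qquad g_B=|\Phi_s'(z_B)|+o(K)\;.
\end{equation}
Since $\Phi_N=\Phi_N'=0$, squares of side $N$ have $h_B=aK+o(K)$.

A cell is \emph{occupied} if $\ell>0$ at its centre. For a path $\gamma$, let $\cN(\gamma)$ be the number of occupied cells it meets, and $\cL(\gamma)$ its $\|\cdot\|$-length inside occupied cells. Its \emph{displacement} $v(\gamma)$ is the difference of its endpoints.

We recall the isomorphism theorem \cite{Sz12,Lu,DPR}. On a transient weighted graph, let $L^u$ be the local times of the interlacement at level $u$. There are free fields $\zeta,\zeta'$ of that graph, with $\zeta'$ independent of $L^u$, such that
\[
L^u+\tfrac12\zeta'^{\,2}=\tfrac12(\zeta+\sqrt{2u})^2 .
\]
If all unbounded connected sets have infinite capacity, one can also require $\zeta+\sqrt{2u}\geq0$ on the interlacement \cite[Theorem 1.1]{DPR}.

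For ${\rm RI}(\alpha)$ this condition holds, because $\{x\}$ has capacity $\pk(x)/2$. The field $\phi=\sqrt{\pi/2}\,\pk\zeta$ is the free field on $\Z^2$ pinned at $0$ (compare \cite{Ro}). Multiplying the identity by $\pi\pk^2$ gives \eqref{eq:RK}, with
\begin{equation}\label{eq:dom}
m_x=\pi\sqrt\alpha\,\pk(x)=2\sqrt\alpha\ln|x|+O(1)\;,\qquad{\rm RI}(\alpha)=\{\ell>0\}\subset\{\phi+m\geq0\}\;.
\end{equation}

We also need the trajectories of ${\rm RI}(\alpha)$ which avoid a lattice disk $A\ni0$. Restricting the intensity measure to them is a further Doob transform. They therefore form the interlacement defined with $\pk_A(x)=\pk(x)-\E_x\pk(X_A)$ in place of $\pk$, where $X_A$ is the entrance point of simple random walk in $A$. So \eqref{eq:RK} holds for them, with free fields vanishing on $A$ and $m=\pi\sqrt\alpha\,\pk_A$.

\subsection{Comparison of the two interlacements}

When working at scale $N$, we dilate the Brownian model by $\sigma=K^6$. The \emph{cost} of a path is then its length in the dilated sausage. In the lattice model we do not dilate. There we consider self-avoiding nearest-neighbour paths and their subarcs, and the cost is the length in the cells of ${\rm RI}(\alpha)$. This changes $T$ by at most $1$.

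\begin{prop}\label{prop:red}
Let $0<a_-<2\sqrt\alpha<a_+$. Both models have the following properties.\\
(i) If $0\in\Lambda$, there is a coupling in which, w.h.p., the cost of each self-avoiding lattice path in $7\Lambda$ is at most the number of its sites in $\{\Phi\geq-a_+K\}$.\\
(ii) There is a coupling with a field $\ell$ such that, w.h.p., each path $\gamma\subset D(N)$ of diameter at least $5$ has cost at least $\max\{\cL(\gamma),\cN(\gamma)/9-1\}$. For fixed $k$ and $\eta>0$, the field $\ell$ is a Ray--Knight field of level $a_-$ on each square $\Lambda'$ of side $2^{-k}N$ with $20\Lambda'\subset D(N)\setminus D(\eta N)$.
\end{prop}

\begin{proof}
Let $\alpha_-=a_-^2/4$ and fix $\alpha_+\in(\alpha,a_+^2/4)$. In the lattice model, use \eqref{eq:dom}, Lemma \ref{lem:std} and ${\rm RI}(\alpha_-)\subset{\rm RI}(\alpha)$.

In the Brownian model, let $I=\sigma\,{\rm BRI}(\alpha)$ and $I^+={\rm RI}(\alpha_+)$. Let $I^-$ be the trace of the trajectories of ${\rm RI}(\alpha_-)$ which avoid $A=D(2\sigma)\cap\Z^2$. We construct a coupling in which, w.h.p.,
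\begin{equation}\label{eq:sand}
I^-\cap D(10N)\subset I+D(\sigma/2)\;,\qquad I\cap D(10N)\subset I^++D(\sigma/2)\;.
\end{equation}
This suffices. A cell of $7\Lambda$ meeting the sausage has its centre within $2\sigma$ of $I^+$, so (i) follows from \eqref{eq:dom} and Lemmas \ref{lem:reg} and \ref{lem:std}. For (ii), take the field $\ell$ of $I^-$ and note that $\pk_A=\pk+O(\ln K)$. If $b$ is an occupied cell met by $\gamma$, then $3b$ lies in the sausage and contains a length at least $1$ of $\gamma$.

Let $R=N^2$ and $R'=e^{K^5}$. Follow each trajectory from its entrance in $D(R)$ to its exit from $D(R')$. On average there are $O(K)$ trajectories, and each later returns to $D(R)$ with probability $O(K^{-4})$. So w.h.p. the stopped paths give the whole trace in $D(R)$.

Now undo the Doob transforms. The stopped paths of $I$ are obtained by running a Poisson$(2\alpha\ln(R'/\sigma))$ number of ordinary Brownian motions from the uniform law on $\partial D(R)$, and keeping those that avoid $D(\sigma)$. On the lattice, the equilibrium measure of $D(R)$ is $\pk$ times its harmonic measure from infinity. Hence the stopped paths of ${\rm RI}(\alpha_\pm)$ have intensity $(2\alpha_\pm+o(1))\ln R'$ times the law of simple random walk from that harmonic measure, restricted to paths avoiding $0$.

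By Poisson thinning, it remains to couple one stopped walk with one stopped Brownian motion. We need, outside an event of probability $O(1/N)$, that each point of either path in $D(10N)$ be within $\sigma/2$ of the other path. In that case the motion avoids $D(\sigma)$ if the walk avoids $A$, and the walk avoids $0$ if the motion avoids $D(\sigma)$.

First start both at the same point $x$, with $R-1<|x|\leq R$. The Koml\'os--Major--Tusn\'ady coupling \cite[Chapter 7]{LL} keeps them within $O(K^5)$ up to time $R'^3$. When one exits $D(R')$, the other does so before returning to $D(R)$. Both statements fail with probability $o(1/N)$.

Next choose $x'$ uniformly on the circle of radius $|x|$. Reflect the motion in the line through $0$ that exchanges $x$ and $x'$, until it hits this line. This preserves the modulus, and changes the path in $D(11N)$ with probability $O(N/R)$. Finally, discard the part before the first visit to $\partial D(R)$, which meets $D(11N)$ with probability $O(1/R)$. This proves \eqref{eq:sand}.
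\end{proof}

\section{Proof of Theorem \ref{th:exp}}\label{sec:exp}

\subsection{Upper bound}

\begin{prop}\label{prop:up}
Let $a,\eta>0$, and call a site \emph{costly} if $\Phi\geq-aK$ there.\\
(i) Two given sites $x,y\in\Lambda$ are w.h.p. joined by a lattice path in $7\Lambda$ with at most $N^{\chi(a)+\eta}$ costly sites.\\
(ii) If $a<a_c$, there is $\beta<1$ such that w.h.p. all pairs of sites of $\Lambda$ are joined by lattice paths in $7\Lambda$ with at most $N^\beta$ costly sites.
\end{prop}

\begin{proof}
The cells met by a path $\gamma$ of diameter at least $5$ form a nearest-neighbour connected set. By Lemma \ref{lem:reg}, for fixed $\xi>0$ the number of costly sites among them is at most
\begin{equation}\label{eq:markov}
N^{a\xi+o(1)}\int_\gamma e^{\xi\Phi}|dz|\;.
\end{equation}

(i) For each power of two $s$ in $[e^{\sqrt K},N]$, take long-way crossings of $x+[0,2s]\times[0,s]$ and $x+[0,s]\times[0,2s]$ which are nearly optimal for the weight $e^{\xi\psi_{1,s}}$. Their union is connected and comes within $N^{o(1)}$ of $x$. Do the same at $y$. In coordinates where $\Lambda=[0,N]^2$, one long-way crossing of $[0,2N]\times[N,2N]$ joins the two unions.

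The $O(K)$ variables $\Phi_s(x),\Phi_s(y)$ have variance at most $K$. So w.h.p. $\Phi_s=o(K)$ on each rectangle of scale $s$. By \eqref{eq:DG} and \eqref{eq:markov}, there are at most $N^{q(\xi)+a\xi+\eta/2}$ costly sites in all. Now choose $\xi$ nearly optimal.

(ii) Choose $\xi$ with $q(\xi)+a\xi<1$, and a power of two $s$ within a factor $2$ of $N^{1-\delta}$. Take such crossings of all $s\times2s$ and $2s\times s$ rectangles of the grid of side $s$ in $3\Lambda$. Their union is connected and comes within $O(s)$ of every site of $\Lambda$. Since $\Phi_s\leq4\sqrt\delta K$ w.h.p., it yields at most $N^{q(\xi)+a\xi+3\delta+4\xi\sqrt\delta}$ costly sites. Take $\delta$ small.
\end{proof}

\subsection{One step of renormalization}

Let $\ell$ be a Ray--Knight field of level $a$ on $\Lambda$. Fix an integer $M$ and put $\mu=K/M$. For $0\leq j\leq M$, let $s_j$ be the largest power of two not exceeding $N^{1-j/M}$. Then $\ln(s_j/s_{j+1})=\mu+O(1)$.

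A \emph{$j$-box} is a dyadic square $B$ of side $s_j$ with $5B\subset9\Lambda$. A \emph{crossing} of $B$ is a path in $3B$ joining $B$ to $\partial(3B)$. Any dyadic square $b$ of side $s_{j+1}$ met by a crossing satisfies $5b\subset5B$, so it is a $(j+1)$-box.

\begin{lem}\label{lem:indep}
Let $B$ be a random $j$-box which is a function of $\ell$. Then w.h.p.
\begin{equation}\label{eq:indep}
h_B=|\Phi_{s_j}(z_B)+aK|+o(K)\;,
\end{equation}
and, if $j<M$, $g_b\leq3\mu$ for all $(j+1)$-boxes $b\subset5B$.
\end{lem}

\begin{proof}
Condition on $\ell$. This fixes $B$ and does not affect the primed fields. W.h.p. $|\Phi'_{s_j}(z_B)|\leq K^{2/3}$. The $O(e^{2\mu})$ variables $\psi'_{s_{j+1},s_j}(z_b)$ have variance $\mu+O(1)$, so w.h.p. they are all at most $5\mu/2$ in absolute value. These bounds are uniform in $B$. Conclude by Lemma \ref{lem:reg} and \eqref{eq:box}.
\end{proof}

Fix $\theta>0$ and put $H_B=\max(h_B,\theta K)$. The next lemma says that the local times obey the LFPP lower bound in all boxes at once.

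\begin{lem}\label{lem:step}
Fix $\xi\geq0$. W.h.p., for all $j<M$, all $j$-boxes $B$ with $h_B\geq\theta K$, and all crossings $\gamma$ of $B$,
\begin{equation}\label{eq:step}
\sum_be^{\xi(H_b-H_B)}\geq\exp\Big\{\mu\Big(q(\xi)-\frac{5\xi}{\theta M}\Big)-o(K)\Big\}\;,
\end{equation}
where the sum is over the $(j+1)$-boxes met by $\gamma$.
\end{lem}

\begin{proof}
The case $\xi=0$ is clear. Let $\xi>0$ and write $\psi=\psi_{s_{j+1},s_j}$. The union of the boxes $b$ contains a crossing of $B$ with length $O(s_{j+1})$ in each box. This path crosses, in the short direction, one of the four $s_j\times3s_j$ rectangles covering $3B\setminus B$. Apply \eqref{eq:DG}, rescaled, to $\psi$ and to $-\psi$. By a union bound and Lemma \ref{lem:reg}, w.h.p., for all $j$, $B$, $\gamma$ and both signs,
\begin{equation}\label{eq:gstep}
\sum_be^{\pm\xi\psi(z_b)}\geq e^{\mu q(\xi)-o(K)}\;.
\end{equation}

Now let $B$ be any box chosen as a function of $\ell$, and suppose $h_B\geq\theta K$. Let $\pm$ be the sign of $\Phi_{s_j}(z_B)+aK$. By Lemma \ref{lem:indep} and \eqref{eq:box}, w.h.p., for all $(j+1)$-boxes $b\subset5B$,
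\begin{align*}
\pm\big(\Phi_{s_j}(z_b)+aK\big)&=H_B+o(K)\;,\\
\pm\big(\Phi_{s_{j+1}}(z_b)+aK\big)&\leq\sqrt{H_b^2+9\mu^2}+o(K)\leq H_b+\frac{5\mu}{\theta M}+o(K)\;.
\end{align*}
Subtracting gives $\pm\psi(z_b)\leq H_b-H_B+5\mu/(\theta M)+o(K)$. With \eqref{eq:gstep}, this proves \eqref{eq:step} for $B$, with an error term and a probability that do not depend on how $B$ was chosen.

Whether \eqref{eq:step} holds with this error term is determined by $\ell$. So we may take for $B$ the first box, in a fixed order, at which it fails, if there is one. Hence w.h.p. there is none.
\end{proof}

\subsection{Lower bound}

\begin{prop}\label{prop:low}
Let $\eps,\theta>0$ and $\eta\in(0,1)$. For all large $M$ the following holds w.h.p. For all $j\leq M$ and all $j$-boxes $B$ with $h_B\geq\eps\ln s_j+3\theta K$, every crossing $\gamma$ of $B$ satisfies
\[
\cN(\gamma)\geq s_j^{\chi(\eps)}N^{-\eta}\;.
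\]
\end{prop}

\begin{proof}
Constants $C$ below depend only on $\eps$ and $\theta$. Give weight $1+N^{-3}$ to occupied cells and $N^{-3}$ to the others. Let $w(B)$ be the least total weight of the cells met by a crossing of $B$. Since $w(B)\leq\cN(\gamma)+25/N$, it is enough to prove $w(B)\geq2s_j^{\chi(\eps)}N^{-\eta}$.

An optimal crossing of $B$ contains a crossing of each $(j+1)$-box $b$ that it meets, and the cells met by the latter lie in $5b$. Hence $\sum_bw(b)\leq25w(B)$. If \eqref{eq:step} holds for $B$, comparison of the two sums produces a box $b$ with
\begin{equation}\label{eq:child}
\ln w(b)\leq\ln w(B)+\xi(H_b-H_B)-\mu q(\xi)+\frac{5\xi\mu}{\theta M}+o(K)\;.
\end{equation}

\medskip
$\bullet$ \emph{First step: a branch of boxes.} Let $U$ be the concave $C^1$ function which vanishes on $[3\theta K,\infty)$, has slope $5/\theta$ on $(-\infty,2\theta K]$, and is quadratic in between. Then
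\[
U\leq0\;,\qquad|U''|\leq C/K\;,\qquad U(x)\leq-5K\quad\text{for }x\leq\theta K.
\]
Assume that \eqref{eq:step} holds for the finitely many $\xi\in M^{-1}\Z\cap[0,5/\theta]$. If some box violates the required bound on $w$, let $B_j$ be the first one, where $j$ is its generation.

Given an $i$-box $B_i$, put $x_i=H_{B_i}-\eps\ln s_i$. Stop if $i=M$ or $h_{B_i}<\theta K$. Otherwise, let $\xi_i$ be $U'(x_i)$ rounded down to a multiple of $1/M$, and let $B_{i+1}$ be the first box given by \eqref{eq:child} for $B_i$ and $\xi_i$. Call the last index $\tau$. The whole branch is a function of $\ell$.

Put $\Delta_i=x_{i+1}-x_i=H_{B_{i+1}}-H_{B_i}+\eps\mu+O(1)$. We have $q(\xi)+\eps\xi\geq\chi(\eps)$ for every $\xi\geq0$, so summing \eqref{eq:child} gives
\begin{equation}\label{eq:sum}
\ln w(B_\tau)\leq\ln w(B_j)+\sum_{i=j}^{\tau-1}\xi_i\Delta_i-(\tau-j)\mu\chi(\eps)+\frac{CK}M\;.
\end{equation}

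\medskip
$\bullet$ \emph{Second step: its quadratic variation is small.} By the chi-square tail and a union bound, w.h.p. all sites $z\in9\Lambda$ satisfy $\sum_{i<M}\psi_{s_{i+1},s_i}(z)^2\leq5K\mu$. Take a site $z\in B_\tau$; it lies in every $5B_i$. Applying \eqref{eq:indep} to each box of the branch, we get w.h.p.
\[
|\Delta_i|\leq|\psi_{s_{i+1},s_i}(z)|+\eps\mu+o(K)\;.
\]
Thus $\sum\Delta_i^2\leq CK^2/M$, and $\sum|\Delta_i|\leq CK$ by Cauchy--Schwarz. As $U(x_j)=0$, Taylor's formula yields
\begin{equation}\label{eq:taylor}
\sum\xi_i\Delta_i\leq U(x_\tau)+\frac CK\sum\Delta_i^2+\frac1M\sum|\Delta_i|\leq U(x_\tau)+\frac{CK}M\;.
\end{equation}

\medskip
$\bullet$ \emph{Final step.} Combine \eqref{eq:sum} and \eqref{eq:taylor}. If $h_{B_\tau}<\theta K$, then $U(x_\tau)\leq-5K$ while $w(B_\tau)\geq N^{-3}$. This gives $\ln w(B_j)\geq2K-CK/M$. Otherwise $\tau=M$ and $B_\tau$ is an occupied cell, so $w(B_\tau)\geq1$. This gives $\ln w(B_j)\geq\chi(\eps)\ln s_j-CK/M$. For $M>C/\eta$, both bounds contradict the choice of $B_j$.
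\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exp}]
For each $N$, consider the radii which lie in $[N/8,N/3]$ after dilation. As $N$ varies, this covers all large radii. The dilation factor is $N^{o(1)}$ and does not affect exponents. Fix $0<a_-<2\sqrt\alpha<a_+$ and $\eta\in(0,1)$.

Take $\Lambda$ centred within distance $1$ of the origin. By Propositions \ref{prop:red}(i) and \ref{prop:up}(i), w.h.p. one can leave $D(N/3)$ at cost at most $N^{\chi(a_+)+\eta}$.

Next cover $\partial D(N/16)$ by a bounded number of squares of side $2^{-10}N$. Any path from $0$ to $\partial D(N/8)$ contains a crossing of one of them. Use Proposition \ref{prop:red}(ii), and apply Proposition \ref{prop:low} in each square with $j=0$, $\eps<a_-$ and $\theta=(a_--\eps)/4$. W.h.p. the cost is at least $N^{\chi(\eps)-2\eta}-1$.

The Borel--Cantelli lemma and the continuity of $\chi$ complete the proof.
\end{proof}

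\section{Proof of Theorem \ref{th:sharp}}\label{sec:sharp}

\subsection{Short paths gain nothing}

For $\delta>0$, let $\cG_\delta$ be the set of points $z$ with $\Phi_s(z)\geq-\delta K$ for all powers of two $s\in[1,N]$.

\begin{prop}\label{prop:rigid}
For every $\delta>0$ there is $\kappa>0$ such that, w.h.p., every path $\gamma\subset7\Lambda$ of length at most $N^{1+\kappa}$ satisfies
\[
\int_\gamma{\mathbf 1}_{\cG_\delta}(z)\,\|dz\|\geq\|v(\gamma)\|-o(N)\;.
\]
\end{prop}

We prove this with $\cG_{18\delta}$ in place of $\cG_\delta$, for $\delta\in(0,1)$. We begin with a deterministic lemma. Let $L\geq4$ be a power of two and $\lambda=\ln L$. A function $f$ is \emph{$t$-regular} on a disk if there
\[
|f|\leq\lambda^2\;,\qquad(t/L)|\nabla f|\leq\delta\lambda/10\;,
\]
and if its mean is at least $-\delta\lambda/10$ on every segment of the disk with length in $[t,2t]$.

A \emph{$t$-piece} is a path with $t\leq|v(\gamma)|\leq2t$. Any path with $|v(\gamma)|\geq t$ can be cut into consecutive $t$-pieces, as follows. Cut whenever the path first reaches distance $t$ from the previous cut point. As soon as the current cut point is within $2t$ of the endpoint, keep the remainder as the last piece.

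The \emph{children} of a $t$-piece are the $(t/L)$-pieces obtained in this way, except that only the first $5L$ are kept if there are more. They all start within $5t$ of the start of their parent.

For $p>0$, $x\in\R$ and $v\in\R^2$, define
\[
W(x)=\frac1{1+e^{-px}}\;,\qquad F(v,x)=W(x)^2\|v\|+W(x)(1-W(x))|v|\;.
\]
Then $F(\cdot,x)$ is a norm, $W|v|\leq F\leq W\|v\|$, and $F$ increases with $x$. The Euclidean term makes the norm strictly convex even when $\|\cdot\|$ is the $\ell^1$ norm.

\begin{lem}\label{lem:det}
There is $p=p(L,\delta)>0$ with the following property. Take a $t$-piece with starting point $z$ and displacement $v$. Let its children have starting points $z_k$ and displacements $v_k$. Given a smooth $f$, put $Z=0$ if $f$ is $t$-regular on $z+D(10t)$, and $Z=\sup_{z+D(10t)}|f|$ otherwise. Then, for all $x\in\R$,
\[
\sum_kF\big(v_k,\,x+f(z_k)+\delta\lambda+Z\big)\geq F(v,x)\;.
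\]
\end{lem}

\begin{proof}
Scale so that $t=1$, and put $y_k=f(z_k)+\delta\lambda+Z$. If $f$ is not regular, then $y_k\geq0$. If it is regular, then $|y_k|\leq2\lambda^2$.

Suppose first that some pieces were discarded. Then $\sum|v_k|\geq5$. Since $\ln W$ is $p$-Lipschitz and increasing, the sum is at least $5e^{-2p\lambda^2}W(x)$. For small $p$ this exceeds $2\sqrt2\,W(x)\geq F(v,x)$.

Otherwise $\sum v_k=v$. If $f$ is not regular, monotonicity and the triangle inequality suffice. So assume that $f$ is regular, write $W=W(x)$, and set
\[
E=\sum|v_k|-|v|\geq0\;,\qquad G(u)=|u|+2W(\|u\|-|u|)\in\big[|u|,2|u|\big]\;.
\]
We have $\partial_xF(u,x)=pW(1-W)G(u)$ and $|\partial_x^2F(u,x)|\leq Cp^2W(1-W)|u|$. The logarithm of $W(1-W)$ is $p$-Lipschitz, and $\sum|v_k|\leq10$. So for $p\lambda^2\leq1$, Taylor's formula and the triangle inequality for $\|\cdot\|$ give
\begin{equation}\label{eq:bracket}
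\sum_kF(v_k,x+y_k)-F(v,x)\geq W(1-W)\Big(E+p\sum_ky_kG(v_k)-Cp^2\lambda^4\Big)\;.
\end{equation}

If $E=0$, the points $z_k$ lie in order on the segment $[z,z+v]$. Comparing a Riemann sum with the mean of $f$ on this segment, we find
\[
\sum_ky_kG(v_k)=G(v)\Big(\delta\lambda+\sum_kf(z_k)\frac{|v_k|}{|v|}\Big)\geq\frac{\delta\lambda}2\;.
\]
Now $W\in[0,1]$, there are at most $5L$ bounded vectors $v_k$, and regular functions are uniformly bounded and Lipschitz. By compactness, there is $E_0=E_0(L,\delta)>0$ such that $\sum y_kG(v_k)\geq\delta\lambda/4$ whenever $E\leq E_0$.

The last factor in \eqref{eq:bracket} is therefore at least $p\delta\lambda/4-Cp^2\lambda^4$ if $E\leq E_0$. If $E>E_0$, it is at least $E_0-40p\lambda^2-Cp^2\lambda^4$. Both are positive for small $p$, uniformly in $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Let $t_0$ be the largest power of two not exceeding $N/K$. Put $t_i=t_0L^{-i}$, and let $J$ be the last index with $t_J\geq1$, so that $J\lambda\leq K$. The fields $f_i=\psi_{t_{i+1},t_i}$, $0\leq i<J$, are independent.

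\medskip
$\bullet$ \emph{First step: choice of $L$.} For a site $w$, put $Y_i(w)=0$ if $f_i$ is $t_i$-regular on $w+D(50t_i)$. Otherwise let $Y_i(w)$ be the supremum $\Sigma$ of $|f_i|+t_{i+1}|\nabla f_i|$ on this disk.

The value of $f_i$ at a point has variance $\lambda$. Its mean on a segment of length of order $t_i$ has variance $O(1)$, uniformly in $L$, because the logarithm is integrable on a line. Use \eqref{eq:grad} to reduce to points and endpoints in a grid of mesh $t_{i+1}$. A union bound shows that regularity fails with probability at most $CL^4e^{-c\delta^2\lambda^2}$. The same discretization gives $\E e^{8\Sigma/\delta}\leq L^{C(\delta)}$.

By Cauchy--Schwarz, we can fix $L$ so large that $\E e^{4Y_i(w)/\delta}\leq2$. Then $\IP(\sum_iY_i(w)>\delta K)\leq2^JN^{-4}\leq N^{-3}$. So w.h.p.
\begin{equation}\label{eq:Y}
\sum_{i<J}Y_i(w)\leq\delta K\qquad\text{for all sites }w\in9\Lambda.
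\end{equation}
Take $p$ from Lemma \ref{lem:det} and $\kappa=p\delta/2$. From now on we assume \eqref{eq:Y} and the bounds of Lemma \ref{lem:reg}.

\medskip
$\bullet$ \emph{Second step: a tree of pieces.} We may assume $|v(\gamma)|\geq t_0$. Cut $\gamma$ into $t_0$-pieces and give each the mark $\delta K$. If a $t_i$-piece with $i<J$ has mark $x\geq-\delta K$, form its children. Give the child starting at $z'$ the mark $x+f_i(z')+\delta\lambda+Z$, with $Z$ as in Lemma \ref{lem:det} for $f=f_i$. All other pieces are leaves. The leaves occupy non-overlapping time intervals of $\gamma$, and by the lemma
\begin{equation}\label{eq:leaves}
\sum_{\text{leaves}}F(\text{displacement},\text{mark})\geq F(v(\gamma),\delta K)\geq(1-2N^{-p\delta})\|v(\gamma)\|\;.
\end{equation}
The leaves with mark below $-\delta K$ contribute at most $\sqrt2N^{-p\delta}N^{1+\kappa}=o(N)$.

\medskip
$\bullet$ \emph{Final step.} Any other leaf is a $t_J$-piece. Let $z_i$ and $x_i\geq-\delta K$ be the starting point and mark of its ancestor in generation $i$. Let $w$ be a site nearest to $z_J$. Then $|z_i-w|\leq11t_i$ for all $i$. Hence the term $Z$ of generation $i$ is at most $Y_i(w)$, and
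\[
f_i(z_{i+1})\leq f_i(w)+11\big(\delta\lambda/10+Y_i(w)\big)\;.
\]
Summing and using \eqref{eq:Y}, we obtain $-\delta K\leq x_i\leq\psi_{t_i,t_0}(w)+16\delta K$ for all $i\leq J$.

By Lemma \ref{lem:reg}, the field $\psi_{t_0,N}$ and the fields $\psi_{s,t}$ with $t/s\leq L$ are $o(K)$. The same is true of the variation of each $\Phi_s$ over bounded distances. Therefore $z_J+D(3t_J)\subset\cG_{18\delta}$.

Let $v$ be the displacement of the leaf. Either the leaf stays in this disk, or it has length at least $3t_J\geq\|v\|$ there. In both cases its $\|\cdot\|$-length in $\cG_{18\delta}$ is at least $\|v\|\geq F(v,x_J)$. The claim follows from \eqref{eq:leaves}.
\end{proof}

\subsection{Cheap paths can be shortened}

A cheap path may be very long, since it moves freely in the vacant set. Above $a_c$, Proposition \ref{prop:low} lets us replace it by one to which Proposition \ref{prop:rigid} applies.

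\begin{prop}\label{prop:full}
Let $\ell$ be a Ray--Knight field of level $a>a_c$ on $\Lambda$. W.h.p., every path $\gamma\subset3\Lambda$ with $\cN(\gamma)\leq20N$ satisfies $\cL(\gamma)\geq\|v(\gamma)\|-o(N)$.
\end{prop}

\begin{proof}
Let $\delta=(a-a_c)/10$. Let $\kappa$ and $e_N=o(N)$ be the exponent and the error term in Proposition \ref{prop:rigid}. Apply Proposition \ref{prop:low} with $\eps=a_c$ and $\theta=\delta$, choosing $\eta$ and then $M$ so that
\[
\omega:=\eta+1/M<\min(\kappa,\delta^2/16)\;.
\]
Call a box \emph{low} if $h_B<(a-5\delta)K$. Unoccupied cells are low, and w.h.p. no $0$-box is low. Since $\chi(a_c)=1$, w.h.p. every crossing of a $j$-box which is not low meets at least $s_jN^{-\eta}$ occupied cells.

Suppose that some $\gamma\subset3\Lambda$ has $\cN(\gamma)\leq20N$ and
\begin{equation}\label{eq:viol}
\cL(\gamma)<\|v(\gamma)\|-e_N-3N/K\;.
\end{equation}
Let $\cF$ be the family of low boxes which meet $\gamma$ and lie in no larger low box. Choose $\gamma$ so that $\cF$ comes first in a fixed order. Then $\cF$ is a function of $\ell$.

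By \eqref{eq:viol}, $\gamma$ has diameter at least $N/K$. So for $j\geq1$ it contains a crossing of each $j$-box that it meets. It therefore meets at most $500N^{1+\eta}/s_j$ $j$-boxes which are not low; this bound also holds for $j=0$. Each $(j+1)$-box of $\cF$ lies in one of them. Hence
\begin{equation}\label{eq:sides}
\sum_{B\in\cF}{\rm side}(B)\leq\sum_{j<M}\frac{500N^{1+\eta}}{s_j}\Big(\frac{s_j}{s_{j+1}}\Big)^2s_{j+1}=O(N^{1+\omega})\;.
\end{equation}

Call a box $B\in\cF$ of side $s$ \emph{exceptional} if $|\Phi_s'(z_B)|>\delta K/2$. Given $\ell$, this has probability at most $2N^{-\delta^2/8}$. By \eqref{eq:sides} and Markov's inequality, w.h.p. the sides of the exceptional boxes add up to at most $N/K$. For any other $B\in\cF$, \eqref{eq:box} gives $|\Phi_s(z_B)+aK|\leq(a-4\delta)K$. Then $\Phi_s\leq-3\delta K$ on $B$, so $B$ is disjoint from $\cG_\delta$.

Now follow $\gamma$. Whenever it meets a box of $\cF$ not used before, go straight to the point of its last visit to this box, and continue from there. This gives a path $\gamma'\subset7\Lambda$ with the same endpoints, which has at most one new segment for each box. The retained parts of $\gamma$ lie in occupied cells, so their total $\|\cdot\|$-length is at most $\cL(\gamma)\leq6N$.

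By \eqref{eq:sides}, $\gamma'$ has length at most $N^{1+\kappa}$. Its $\|\cdot\|$-length in $\cG_\delta$ is at most $\cL(\gamma)+2N/K$. In view of \eqref{eq:viol}, this contradicts Proposition \ref{prop:rigid}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
For (i) and (ii), by the Borel--Cantelli lemma it is enough to argue w.h.p. for all $x$ with $N/8\leq|x|\leq N/3$ after dilation.

(i) Combine Propositions \ref{prop:red}(i) and \ref{prop:up}(ii), with $2\sqrt\alpha<a_+<a_c$.

(ii) Clearly $T(x)\leq\|x\|+1$. For the lower bound, fix a small $\eta>0$ and use Proposition \ref{prop:red}(ii) with $a_->a_c$. Cover $D(N/2)\setminus D(\eta N)$ by a bounded number of squares $\Lambda'$ of side $N'=2^{-k}N\leq\eta N/100$. W.h.p. Proposition \ref{prop:full} holds in all of them.

Take a path from $0$ to $x$. Stop it when its norm first equals $\|x\|$, and keep the part after its last visit to $D(\eta N)$. Cut this part whenever it first reaches distance $N'/2$ from the previous cut point. Each complete piece $\gamma$ lies in some $3\Lambda'$. If $\cN(\gamma)>20N'$, its cost exceeds $N'\geq\|v(\gamma)\|$. Otherwise its cost is at least $\cL(\gamma)\geq(1-o(1))\|v(\gamma)\|$. By the triangle inequality, the total cost is at least $(1-o(1))(\|x\|-2\eta N)$. Let $\eta\to0$.

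(iii) Since $q(1/\sqrt6)=5/6$, we have $a_c\geq1/\sqrt6$, that is, $\alpha_c\geq1/24$.

For the other bound, take $\kappa$ from Proposition \ref{prop:rigid} with $\delta=1$. Choose $a\in(1,\sqrt2)$ with $2-a^2/2<1+\kappa$. By Markov's inequality, w.h.p. $9\Lambda$ has $o(N^{1+\kappa})$ sites with $\Phi<-aK$.

Suppose that $a<a_c$. By Proposition \ref{prop:up}(ii), opposite corners of $\Lambda$ are joined by a self-avoiding lattice path with $o(N)$ sites in $\{\Phi\geq-aK\}$. This path has length at most $N^{1+\kappa}$. Since $a>1$, it has length $o(N)$ in $\cG_1$. This contradicts Proposition \ref{prop:rigid}. Hence $a_c\leq a<\sqrt2$, that is, $\alpha_c<1/2$.
\end{proof}

\section{Proofs for Section \ref{sec:restorus}}\label{sec:torus}

Run the walk in continuous time, at rate $1$, from a site $o$. Let $\tau_t$ be the moment when it has spent time $t$ at $o$, and $L_x$ the time spent at $x$ before $\tau_t$. Then $\tau_t$ has mean $n^2t$ and variance $O(n^4t\ln n)$. Take $t=\frac{a^2}\pi\ln^2n$. With probability tending to $1$, the trace in Theorem \ref{th:torus} lies between the traces at $\tau_t$ for any fixed values $a=a_-<2\sqrt\alpha$ and $a=a_+>2\sqrt\alpha$.

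Put $\ell=\sqrt{\pi L}$. The generalized Ray--Knight theorem \cite{EKMRS} states that \eqref{eq:RK} holds on the whole torus, with $m=a\ln n$ and free fields pinned at $o$. Moreover, $\ell$ is stochastically dominated by $\max(\phi+m,0)$ \cite[Theorem 3.1]{Zh}.

Cover the torus by a bounded number of overlapping squares $\Lambda$, whose side $N$ is the power of two in $(n/100,n/50]$. For each of them, $\phi$ has the law of $\tilde\phi-\tilde\phi_o$, where $\tilde\phi$ is pinned outside $20\Lambda$. All variances are $O(K)$, so $\phi$ is standard by Lemma \ref{lem:std}(ii). Thus $\ell$ is a Ray--Knight field of level $a$ on each square. In a suitable coupling its support in $9\Lambda$ lies w.h.p. in $\{\Phi\geq-aK-o(K)\}$.

The upper bound in (i), and (ii), now follow from Proposition \ref{prop:up}, by passing through a bounded number of deterministic intermediate sites. For the lower bound in (i), apply Proposition \ref{prop:low} with $j=0$ to a square containing $x_n$, of side a small enough fixed fraction of $N$.

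For (iii), cut a self-avoiding path from $x$ to $y$ whenever it first reaches distance $N/2$ from the previous cut point. As in the proof of Theorem \ref{th:sharp}(ii), Proposition \ref{prop:full} shows that each complete piece $\gamma$ costs at least $(1-o(1))\|v(\gamma)\|$. The last piece costs at least $\|v(\gamma)\|-o(N)$. Hence $T^{(n)}(x,y)\geq d(x,y)-o(n)$ for all $x,y$. Since $T^{(n)}\leq d+1$, Theorem \ref{th:torus} is proved. \qed

\end{document}
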